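\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Subconvexity with dropping conductor]{Subconvex bound for $\mathrm{GL}(n+1)\times\mathrm{GL}(n)$ $L$-functions: spectral aspect with dropping conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq2$, and let $\phi$ and $f$ be Hecke--Maass cusp forms for $\mathrm{SL}(n+1,\Z)$ and $\mathrm{SL}(n,\Z)$, each with spectral parameters in generic position at height $T$. We prove the subconvex bound
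$$L(\phi\times f,1/2+it)\ll_n C(\phi\times f,t)^{1/4-\delta},\qquad \delta=\delta(n)>0,$$
uniformly in $\phi$, $f$ and $t\in\R$. Nothing is assumed about the position of the parameters of $\phi$ relative to those of $f$. In particular the conductor may drop from $T^{n^2+n}$ all the way to $T^{n^2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An automorphic $L$-function of analytic conductor $C$ is $O(C^{1/4+\epsilon})$ on the critical line. The subconvexity problem asks for an exponent smaller than $1/4$. In degrees one and two, Michel and Venkatesh \cite{MV} solved it in all aspects simultaneously.

For $GL(3)$ and $GL(3)\times GL(2)$, with the $GL(3)$ form fixed, the first results are those of Li \cite{Li} and Munshi \cite{Mu1,Mu2}. Blomer and Buttcane \cite{BB} were the first to let the $GL(3)$ form vary, with spectral parameters away from the walls of the Weyl chamber. Kumar, Mallesham and Singh \cite{KMS} used the delta method to treat $GL(3)\times GL(2)$ with parameters approaching a wall, and Sharma \cite{Sh} treated generic parameters. In arbitrary rank, Nelson proved subconvexity for $U(n+1)\times U(n)$ \cite{N1} and for standard $L$-functions \cite{N2}. Yang \cite{Y} did so for $GL(n+1)\times GL(n)$ with the second factor fixed, and Marshall \cite{Ma} and Hu--Nelson \cite{HN} obtained analogues at finite places.

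Let $\phi$ and $f$ be Hecke--Maass cusp forms of full level, whose archimedean components are induced from the characters $|\cdot|^{it_k}$ and $|\cdot|^{i\mu_j}$ respectively. The conductor of $L(\phi\times f,1/2+it)$ is
$$C(\phi\times f,t)=\prod_{j,k}(1+|t+t_k+\mu_j|).$$
The higher rank results above require all the factors in this product to have essentially the same size. When this fails, the conductor is said to \emph{drop}. Subconvexity in higher rank with dropping conductor is singled out as an open problem in \cite[Remark 1.4]{HN}. Huang \cite{Hu} allows a moderate drop for $GL(3)\times GL(2)$ with the $GL(3)$ form fixed. Hu, Michel and Nelson \cite{HMN} allow a substantial drop in the level aspect for products of $GL(2)$ forms.

In this article both forms vary. We say that they are in \emph{generic position} at height $T\geq2$ if
\begin{equation}\label{generic}
|t_j|,\ |\mu_j|\leq T,\qquad |t_j-t_k|,\ |\mu_j-\mu_k|\geq T^{1-\eta}\quad(j\neq k).
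\end{equation}
This is a condition on each form separately. For such forms we remove the hypothesis on the conductor altogether.

\begin{theorem}\label{main}
For each $n\geq2$ there are $\eta,\delta>0$ with the following property. Let $\phi$ and $f$ be Hecke--Maass cusp forms for $SL(n+1,\Z)$ and $SL(n,\Z)$ satisfying \eqref{generic}. Then for every real $t$ we have
\begin{equation}\label{bound}
L(\phi\times f,1/2+it)\ll C(\phi\times f,t)^{1/4-\delta},
\end{equation}
where the implied constant depends only on $n$.
\end{theorem}

As many as $n$ of the gamma factors may have bounded parameters here. For $n=2$ we may take $\phi$ to be the Gelbart--Jacquet lift of a form $g$. This gives an individual subconvex bound in the transition range $t_f\approx2t_g$ of the $L^4$-norm problem, a range studied on average by Humphries and Khan \cite{HK}.

\begin{corollary}
There is an absolute $\delta>0$ such that, for Hecke--Maass cusp forms $f,g$ for $SL(2,\Z)$ with spectral parameters $t_g\leq t_f\leq3t_g$,
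$$L(\mathrm{Ad}\,g\times f,1/2)\ll t_g^{1-\delta}(1+|t_f-2t_g|)^{1/2}.$$
\end{corollary}

We deduce Theorem \ref{main} from a more general result, which allows other ranks as well as parameters on the walls.

\begin{theorem}\label{clusters}
Let $a,b,m,n$ be positive integers with $bm-an=1$. There are $\eta,\delta>0$ with the following property. Let $\phi$ and $f$ be Hecke--Maass cusp forms for $SL(n,\Z)$ and $SL(m,\Z)$ with real spectral parameters. Put $\nu_k=-t-t_k$, and let $|\mu_j|,|\nu_k|\leq T$. Suppose that the list of these $m+n$ numbers has disjoint proper sublists $B_1,\dots,B_s$, with $s\geq0$, such that:
\begin{enumerate}
\item[(i)] $B_i$ consists of $m_i$ of the $\mu$'s and $n_i\geq1$ of the $\nu$'s, where $bm_i-an_i=1$;
\item[(ii)] there is $D_i\geq1$ with $D_i\leq1+|\mu-\nu|\leq D_iT^\eta$ for all $\mu,\nu\in B_i$;
\item[(iii)] $|\mu-\nu|\geq T^{1-\eta}$ unless $\mu$ and $\nu$ lie in a common $B_i$, and $|\mu-\mu'|\geq T^{1-\eta}$ whenever $\mu\in B_i$ and $\mu'\notin B_i$.
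\end{enumerate}
Then \eqref{bound} holds, with an implied constant depending only on $a,b,m,n$.
\end{theorem}

\begin{remark}
The choice $b=a+1$ extends Theorem \ref{main} to $GL(n)\times GL(m)$ whenever $n>m\geq2$ and $n-m$ divides $m-1$. The choice $a=b=1$ covers, for example, a $GL(3)$ form on the wall, with parameters $(T,T,-2T)+O(1)$, against a $GL(2)$ form with parameters $(T,-T)+O(1)$.
\end{remark}

\begin{remark}
The exponent $\delta$ is effective but small, and we have not computed it. We do not claim to improve the exponents of \cite{KMS,Sh} in their ranges. Nor do our hypotheses cover a self-dual $GL(3)$ form against a \emph{fixed} $GL(2)$ form, which is the case needed for quantum unique ergodicity.
\end{remark}

\subsection{Main inputs in the proofs}
We amplify a period, in the tradition of Iwaniec--Sarnak \cite{IS}, and use microlocalized vectors as in Nelson--Venkatesh \cite{NV}. The idea of bounding the off-diagonal terms by averaging along a subgroup is Marshall's, and the use of the centre of the smaller group for this purpose is Nelson's (see \cite{N1}). Isobaric powers are used to adjust ranks in \cite{N2,Y}. Bounding mass by counting lattice vectors is familiar from \cite{ELMV}.

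There are three further inputs. First, for suitable isobaric powers, the repetition of the spectral parameters shrinks the family by exactly the amount that compensates for the drop in the conductor. Second, we construct a test vector adapted to parameters that cluster at several scales, and compute its zeta integral from identities in the enveloping algebra (Lemma \ref{arch}). Third, both factors are now Eisenstein series, and we control their mass by a Rankin--Selberg unfolding with two lattice vectors (Lemma \ref{mass}).

\subsection{Sketch of the proof of Theorem \ref{main}}
Consider the extreme case, where $t=0$ and every $\mu_j$ is within $O(1)$ of some $-t_k$. Then $C=C(\phi\times f,0)\asymp T^{n^2}$. A unit spectral window around $\phi$ has Plancherel measure $T^{n(n+1)/2}$, which exceeds $C^{1/2}$. So even the Lindel\"of hypothesis for the second moment over this window would not recover convexity.

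We pass instead to
$$\Pi=f^{\boxplus n}\ \text{ on } GL(n^2),\qquad \Sigma=\widetilde\phi^{\,\boxplus(n-1)}\ \text{ on } H=GL(n^2-1).$$
Then $L(\Pi\times\widetilde\Sigma,s)=L(\phi\times f,s)^{n(n-1)}$ has conductor $T^{n^3(n-1)}$. Each parameter of $\Pi$ occurs $n$ times, so a unit window around $\Pi$ has measure only $F=T^{n^3(n-1)/2}$. This is exactly the square root of the conductor.

We write $F^{-1/2}L(\Pi\times\widetilde\Sigma,1/2)$ as the inner product of a unit vector in $\Pi$ with a Poincar\'e series of size about one, supported on a thin neighbourhood of a family of $H$-orbits. Amplification wins if the Hecke translates of this neighbourhood rarely overlap. Moving along the centre of $H$ destroys an overlap, unless a short lattice vector lies near a certain hyperplane. Lemma \ref{mass} shows that this event carries little mass. The same lemma disposes of the cusp.

\subsection{Notations}
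Implied constants depend only on the ranks and on $\epsilon$, which is arbitrarily small and may change from line to line. We write $A\asymp B$ for $A\ll B\ll A$. The parameter $T$ is large, and $2\leq U\leq T$. Vectors are rows unless stated otherwise, and $e=(0,\dots,0,1)$. In $G_d=GL(d)$, the group $P_d$ is the stabilizer of $e$, $N_d$ is the upper unipotent subgroup and $K$ is the standard maximal compact subgroup. We write $[G]=G(\Q)\bs G(\A)$, and $\psi$ is the standard character of $\A/\Q$ or of $N_d(\A)$.

\section{Preliminaries}

\subsection{Background on isobaric representations}
We call a representation $\Pi=\pi_1\boxplus\dots\boxplus\pi_b$ of $G_d(\A)$ \emph{controlled} if:
\begin{itemize}
\item each $\pi_i$ is unitary, cuspidal and unramified at all finite places;
\item $\Pi_\infty$ is induced from characters $|\cdot|^{i\mu_j}$, with $\mu_j$ real and $O(T)$;
\item a relation $\pi_j=\pi_i\otimes|\det|^{iy}$ with $i\neq j$ can hold only when $|y|\geq1/U$.
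\end{itemize}
By \cite{LRS}, the Satake parameters at $p$ have absolute value at most $p^{1/2-\kappa}$, where $\kappa=1/(d^2+1)$. The theorem of Xiannan Li \cite{XL} and the Phragm\'en--Lindel\"of principle give the convexity bound for Rankin--Selberg $L$-functions, and also
\begin{equation}\label{edge}
L(\pi_i\times\widetilde\pi_j,1)\ll UT^\epsilon\quad(i\neq j),\qquad L(\Pi\times\widetilde\Pi,1+\epsilon)\ll T^\epsilon.
\end{equation}

Every local component of $\Pi$ is irreducible, unitary and generic. The form $\int_{N_d\bs P_d}|W|^2$ on its Whittaker model is invariant \cite{Be,JS}, and restriction to $P_d(\R)$ identifies $\Pi_\infty$ with $L^2(N_d\bs P_d,\psi)$. At a finite place we rescale this norm so that the spherical function with $W(1)=1$ has norm one. By \cite{LRS} the scaling factor is $\asymp1$.

All the vectors that we use are smooth, are spherical outside $O(1)$ places, and have level $T^{O(1)}$. With $\Omega\geq0$ the Casimir operator of $O(d)$, we put
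$$\|v\|_+=\|(1+\Omega)^\epsilon v\|.$$

For $v\in\Pi$, let $\varphi_v$ be the automorphic form whose Whittaker function $W_v$ is the product of the local ones. It is a unitary Eisenstein series multiplied by $\prod_{i<j}L(\pi_i\times\widetilde\pi_j,1)$ \cite{Sha}. The inducing section has norm $\|v\|$, because the archimedean Jacquet integral is unitary \cite[Appendix A]{FLO}. The map $\varphi(g)\mapsto\varphi({}^tg^{-1})$ is an isometry from $\Pi$ to $\widetilde\Pi$. We refer to it as \emph{duality}.

Let $V_r$ be the span of the last $r$ basis vectors and $Q_r$ its stabilizer. For a set $J$ of indices let $\Pi_J=\boxplus_{j\in J}\pi_j$. Langlands' formula for the constant term reads
\begin{equation}\label{constant}
(\varphi_v)_{Q_r}(mk)=\delta_{Q_r}(m)^{1/2}\sum_{J:\ \operatorname{rank}\Pi_J=r}c_J\,\varphi_{v_J(k)}(m),\qquad m\in(G_{d-r}\times G_r)(\A).
\end{equation}
Here $v\mapsto v_J$ is a unitary intertwining operator from $\Pi$ to $\operatorname{Ind}_{Q_r}^{G_d}(\Pi_{J^c}\otimes\Pi_J)$. Comparing the normalizing factors on the two sides and using \eqref{edge}, we get
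$$|c_J|=\prod_{i\notin J,\ j\in J}|L(\pi_i\times\widetilde\pi_j,1)|\ll U^{O(1)}T^\epsilon.$$
We also have $\int_K\|v_J(k)\|_+^2\,dk\ll\|v\|_+^2$.

\subsection{The matrix of Lie derivatives}
Let $e_{jk}$ be the matrix units of $\mathfrak{gl}_d$, acting on $\Pi_\infty$. Let $\E$ be the matrix of operators
$$\E_{jk}=-i\left(e_{kj}+\tfrac{d-1}{2}\delta_{jk}\right),\qquad\text{so that}\qquad\Pi(g)^{-1}\E\,\Pi(g)=g\E g^{-1}.$$
The quantum Cramer rule for the Capelli determinant \cite[\S1.9, \S7.1]{Mo} is the identity of formal series in $z^{-1}$
\begin{equation}\label{cramer}
\big((z-\E)^{-1}\big)_{dd}=C_{d-1}(z)\prod_{j=1}^d(z-\mu_j)^{-1}.
\end{equation}
Here $C_{d-1}(z)$ has coefficients in the centre of the enveloping algebra of $\mathfrak{gl}_{d-1}$. On a principal series with parameters $\nu_k$ it acts by $\prod_k(z-\nu_k-i/2)$.

We define the determinant of a matrix of operators by averaging the Leibniz formula over all orderings of the factors. It is multiplicative with respect to scalar matrices on either side. For $w\in\R^d$, let $\Delta_w$ be the determinant with rows $w,w\E,\dots,w\E^{d-1}$. Then
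\begin{equation}\label{semi}
\Pi(g)^{-1}\Delta_e\Pi(g)=(\det g)^{-1}\Delta_{eg}.
\end{equation}

\begin{lemma}\label{det}
For $g\in P_d(\R)$ we have $W_{\Delta_ev}(g)=c_0\det(g)W_v(g)$, where $c_0=\pm(2\pi)^{d(d-1)/2}$.
\end{lemma}

\begin{proof}
By \eqref{semi} it suffices to take $g=1$. The element $\Delta_e$ has degree at most $D=d(d-1)/2$. It has weight $(1,\dots,1,1-d)$, which is a sum of $D$ simple roots. Expand it in a Poincar\'e--Birkhoff--Witt basis with the positive root vectors on the left. A monomial contributes to the value at $1$ only if all its positive root vectors are simple. By its weight it then has at least $D$ of them, and so it has no other factors. Hence $c_0$ is the value of the principal symbol of $\Delta_e$ at the matrix having $2\pi$ just below the diagonal and zeros elsewhere.
\end{proof}

\subsection{Fourier expansion along the mirabolic subgroup}
For $\varphi=\varphi_v$ and $1\leq r\leq d$ put
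$$\varphi^{(r)}(g)=\int_{[N_r]}\varphi_{Q_r}(\diag(1,u)g)\overline{\psi(u)}\,du.$$
Let $S_r\subset P_d$ be generated by $G_{d-r}$, $N_r$ and the unipotent radical of $Q_r$. We expand in Fourier series one column at a time, as Piatetski-Shapiro and Shalika do for cusp forms, but keep the constant terms (compare \cite{IY}). This gives
$$\varphi(g)=\sum_{r=1}^d\ \sum_{\gamma\in S_r(\Q)\bs P_d(\Q)}\varphi^{(r)}(\gamma g).$$
Group the terms according to the subspace $V_r\gamma$, and move $e$ to an arbitrary nonzero $z\in\Q^d$. We obtain an expansion over rational subspaces,
\begin{equation}\label{expansion}
\varphi=\sum_{V\ni z}\varphi_{z,V}.
\end{equation}
Applying Parseval's identity at each step also gives
\begin{equation}\label{parseval}
\int_{P_d(\Q)\bs G_d(\A)}\Big|\sum_{\gamma\in S_r(\Q)\bs P_d(\Q)}(\chi\varphi^{(r)})(\gamma g)\Big|^2\omega(g)\,dg=\int_{S_r(\Q)\bs G_d(\A)}|\chi\varphi^{(r)}|^2\omega\,dg.
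\end{equation}
Here $\omega\geq0$ is any function of $eg$ and $|\det g|$. The function $\chi$ is bounded, and is left invariant under $S_r(\Q)$ and under the adelic points of the unipotent radical of $S_r$.

If $v$ vanishes in the Jacquet module at $p$ for the stabilizer of $Vg_p$, then $\varphi_{z,V}(g)=0$. We say that a nonzero $z\in\Q_p^d$ is \emph{cuspidal for $v$} if $v$ vanishes in the Jacquet module for the stabilizer of every proper subspace containing $z$.

\begin{lemma}\label{RS}
Let $S\ni\infty$ be a set of $O(1)$ places. Let $\Psi:\A^d\to\Pi$ be the product of a function $\Psi_S$ on $\Q_S^d$ and, for each $p\notin S$, of $1_{\Z_p^d}$ times the spherical vector. Then
$$\int_{N_d(\A)\bs G_d(\A)}|W_{\Psi(eg)}(g)|^2|\det g|^{1+\epsilon}dg\ll T^{O(\epsilon)}\int_{\Q_S^d}\|\Psi_S(z)\|_+^2|z|^{d\epsilon}dz.$$
Suppose also that, for some prime $p$, the component $z_p$ is cuspidal for $\Psi(z)$ whenever $\Psi(z)\neq0$. Then the left side equals
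$$\int_{[G_d]}\sum_{z\in\Q^d}|\varphi_{\Psi(zg)}(g)|^2|\det g|^{1+\epsilon}dg.$$
\end{lemma}

\begin{proof}
The places outside $S$ contribute $L^S(\Pi\times\widetilde\Pi,1+\epsilon)\ll T^\epsilon$. At $S$, write $g=g'g_z$, where $g'\in P_d$ and $g_z$ is a scalar multiple of an element of $K$ with last row $z$. Then $|\det g|\,dg=d_rg'\,dz$. So it suffices to show that
$$\int_{N_d(\Q_S)\bs P_d(\Q_S)}|W_v|^2|\det|^\epsilon\ll T^{O(\epsilon)}\|v\|_+^2.$$
At a finite place we have $|\det|\leq T^{O(1)}$ on the support, by the bound on the level. At infinity, Lemma \ref{det} and ellipticity give $\det^2\ll(T^2+\Omega)^{d(d-1)/2}$ as quadratic forms. We raise this inequality to the power $\epsilon/2$ by the L\"owner--Heinz theorem.

For the last assertion, unfold the sum over $z$. Only $r=d$ survives in the Fourier expansion, and \eqref{parseval} applies.
\end{proof}

\section{Set Up}

Let $d\geq2$. Let $\Pi$ and $\Sigma$ be controlled representations of $G_d(\A)$ and $G_{d-1}(\A)$, with parameters $\mu_1\leq\dots\leq\mu_d$ and $\nu_1,\dots,\nu_{d-1}$. Suppose that $\{1,\dots,d\}$ is partitioned into intervals $I$, each having a real centre $c_I$ and a radius $R_I\in[\log T,T]$. We require that $|\mu_j-c_I|\leq R_I$ for $j\in I$, and that the discs $|z-c_I|\leq3R_I$ be disjoint. Write $R_j=R_I$ for $j\in I$, and put
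$$r_{jk}=|\mu_j-\mu_k|+R_j+R_k,\qquad F=\prod_{j<k}r_{jk}.$$
Let $L^{(6)}$ denote the $L$-function with the Euler factors at $2$ and $3$ removed.

\begin{proposition}\label{key}
There are $A,\delta_0>0$, depending only on $d$, with the following property. Assume that $U\leq T^{\delta_0}$ and that
\begin{enumerate}
\item[(H1)] $R_I\prod_k(R_I+|c_I-\nu_k|)\leq U\prod_j(R_I+|c_I-\mu_j|)$ for every $I$;
\item[(H2)] every cuspidal constituent of $\Sigma$ has a parameter at distance at least $T/U$ from all the $\mu_j$.
\end{enumerate}
Then
$$L^{(6)}(\Pi\times\widetilde\Sigma,1/2)\ll U^AF^{1/2}T^{-\delta_0}.$$
\end{proposition}

The proof is completed in Section \ref{offsec}. Twisting $\Pi$ and $\Sigma$ by the same character, we may assume that $\Pi$ has trivial central character. Put $G=PGL(d)$, and embed $H=G_{d-1}$ by $h\mapsto\diag(h,1)$. Write
$$n(x)=\begin{pmatrix}1_{d-1}&x\\0&1\end{pmatrix},\qquad\bar n(y)=\begin{pmatrix}1_{d-1}&0\\y&1\end{pmatrix}.$$
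Let $\fe_0=\diag(0,\dots,0,1)$. The map $g\mapsto\fe(g)=g^{-1}\fe_0g$ identifies $H\bs G$ with the space of idempotents of rank one. The elements $n(x)k$ with $k\in O(d)$ cover $H(\R)\bs G(\R)$, and $dx\,dk$ is the invariant measure.

A \emph{section} is a function $\theta:G(\A)\to\Sigma$ with $\theta(hg)=\Sigma(h)\theta(g)$. Its norm is taken in $L^2(H(\A)\bs G(\A))$, and we regard its support as a set of idempotents. It defines the scalar function $\theta[g]=\varphi_{\theta(g)}(1)$ on $H(\Q)\bs G(\A)$. We shall study
$$\mathcal P(v,\theta)=\int_{H(\Q)\bs G(\A)}\varphi_v(g)\overline{\theta[g]}\,dg.$$

We now choose the finite components of $v$ and $\theta$. For $p\geq5$ let $v_p$ be spherical. Let $\theta_p$ be supported on $H(\Q_p)K_p$ and equal to the spherical vector on $K_p$.

At $2$, let $v_2\in\Pi_2$ have Kirillov function supported on $N_d(\Q_2)P_d(\Z_2)$ and equal to $1$ on $P_d(\Z_2)$. Define $u_2\in\Sigma_2$ in the same way. The usual inductive proof that these vectors exist (see \cite{BZ}) obtains them from the spherical vectors by compactly supported measures on the mirabolic subgroups, and these measures do not depend on the representations. So both vectors have level dividing $2^{j_0}$, for some $j_0\geq1$ depending only on $d$.

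Call a $2$-adic vector \emph{marked} if it is congruent to $(0,\dots,0,\text{unit})$ modulo $2^{j_0}$. Compactly supported Kirillov functions vanish in the Jacquet modules for all proper standard parabolic subgroups \cite{BZ}. Hence marked vectors are cuspidal for $v_2$ and, in dimension $d-1$, for $u_2$. We define
$$\theta_2(n(x)\bar n(y))=\psi(x_{d-1})u_2\qquad\text{for }x\in2^{-j_0}\Z_2^{d-1},\ y\in2^{2j_0}\Z_2^{d-1},$$
and let $\theta_2$ vanish off the $H(\Q_2)$-translates of this set.

At $3$, we make the same construction for $\widetilde\Pi$ and $\widetilde\Sigma$, and transport it to $\Pi$ and $\Sigma$ by duality. Thus duality interchanges the roles of $2$ and $3$.

At infinity put
$$Z(v,u)=\int_{N_{d-1}(\R)\bs H(\R)}W_v(h)\overline{W_u(h)}\,dh.$$
By temperedness this converges absolutely, and it still does after inserting $|\det h|^{1/2}$ \cite{J}.

\begin{lemma}\label{period}
If $\theta_\infty$ is smooth and compactly supported modulo $H(\R)$, then
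$$|\mathcal P(v,\theta)|\asymp|L^{(6)}(\Pi\times\widetilde\Sigma,1/2)|\ \Big|\int_{H(\R)\bs G(\R)}Z(\Pi(g)v_\infty,\theta_\infty(g))\,dg\Big|.$$
\end{lemma}

\begin{proof}
Let $g$ lie in the support of $\theta$. By the choice at $2$, the function $h\mapsto\varphi_v(hg)$ equals its Whittaker expansion. Therefore
$$\int_{[H]}\varphi_v(hg)\overline{\theta[hg]}|\det h|^s\,dh$$
converges absolutely for large $\Re s$, and unfolds to the Rankin--Selberg integral \cite{JPSS}. By duality it also converges for large $-\Re s$, so it is entire. We evaluate it at $s=0$.

The primes $p\geq5$ give the $L$-value. At $2$, the $x$-integral restricts the last row of $h$ to be congruent to $e$ modulo $2^{j_0}$, and the local factor is a positive constant. At $3$, the local functional equation gives a positive constant times a central gamma factor, which has modulus one.
\end{proof}

\section{Estimates for the archimedean integral}

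For a $d\times d$ matrix $B$, let $B'$ denote its upper left block of size $d-1$. Let $\E_H$ be the analogue of $\E$ for $\Sigma_\infty$.

\begin{lemma}\label{arch}
Assume \textup{(H1)}. There are a real matrix $\tau=O(T)$ with eigenvalues $\mu_j$, a real number $\tau_0$, a vector $v_\infty$ with $\|v_\infty\|_+\ll T^\epsilon$, and a smooth section $\theta_\infty$, with the following properties.
\begin{enumerate}
\item[(a)] All $\fe,\fe_1$ in the support of $\theta_\infty$ satisfy
$$\|\fe\|\ll U,\qquad\tr(\fe\fe_1)\geq1/2,\qquad|\tr(\fe\tau)-\tau_0|\leq T^{3/4}.$$
\item[(b)] We have $\|\theta_\infty\|\ll1$, and the right derivatives of any fixed order have norm $T^{O(1)}$. Moreover, with $g=n(x)k$,
$$\iint\big\|(\E_H-(g\tau g^{-1})')\theta_\infty(g)\big\|^2dx\,dk\ll U^{O(1)}T.$$
\item[(c)] The integral in Lemma \ref{period} has absolute value $\gg U^{-O(1)}F^{-1/2}$.
\end{enumerate}
\end{lemma}

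\begin{proof}
\emph{Step 1: a wave packet.} Induce $\Pi_\infty$ from the upper triangular subgroup, and realize it on $L^2(\bar N)$, where $\bar N$ is the lower unipotent group. Let $\partial_{kj}$ be differentiation along left multiplication by $1+se_{kj}$. For a column $\mathbf f$ of vectors in the induced model, the product rule gives
$$(g\E\mathbf f)_j=-i\Big(\sum_k\partial_{kj}(g\mathbf f)_k-\tfrac{d+1}2(g\mathbf f)_j\Big).$$
By the transformation law under the Borel subgroup, the terms with $k\leq j$ in the sum add up to $(i\mu_j+\frac{d+1}2)(g\mathbf f)_j$. Hence, on $\bar N$,
\begin{equation}\label{triangular}
\E=g^{-1}\mathbf Lg,
\end{equation}
where $\mathbf L$ is upper triangular, with $\mathbf L_{jj}=\mu_j$ and $\mathbf L_{jk}=-i\partial_{kj}$ for $j<k$.

Let $\tau_{jj}=\mu_j$, and let $\tau_{j,j+1}=R_I$ when $j,j+1\in I$. Let all other entries of $\tau$ be zero. Consider the functions
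$$\Big(\prod_{j<k}r_{jk}^{1/4}\Big)\exp\Big(i\sum_j\tau_{j,j+1}g_{j+1,j}\Big)\,\beta\big((r_{jk}^{1/2}g_{kj})_{j<k}\big),\qquad\beta\in C_c^\infty.$$
We call an operator $O(c)$ if, after division by $c$, it preserves bounded sets of $\beta$'s, uniformly in the parameters. Let $v^0$ be the unit vector given by a fixed $\beta$.

For $j<k$ we have $\partial_{kj}=\partial/\partial g_{kj}+\sum_{l<j}g_{jl}\,\partial/\partial g_{kl}$. Since $r_{lk}\leq r_{lj}+r_{jk}$, it follows that
\begin{equation}\label{basic}
g_{kj}=O(r_{jk}^{-1/2}),\qquad\mathbf L_{jk}=\tau_{jk}+O(r_{jk}^{1/2}).
\end{equation}
Each entry of $[\tau,g]$ is a sum of terms $O(r_{jk})g_{kj}$. Therefore
\begin{equation}\label{firstorder}
\E=\tau+O(T^{1/2}).
\end{equation}

We need finer information inside the discs. For $0\leq l<|I|$, consider the function equal to $((z-c_I)/R_I)^l$ on the disc of $I$ and to $0$ on the other discs. Let $\xi_{I,l}$ be a polynomial interpolating it at the $\mu_j$, with multiplicities. These $d$ polynomials form a basis modulo $\prod_j(z-\mu_j)$, and this product annihilates $\mathbf L$ and $\tau$. For $\xi=\xi_{I,l}$ we have, in terms of divided differences,
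$$\xi(\mathbf L)_{jk}=\sum_{j=i_0<\dots<i_s=k}\xi[\mu_{i_0},\dots,\mu_{i_s}]\,\mathbf L_{i_0i_1}\cdots\mathbf L_{i_{s-1}i_s},$$
and similarly for $\xi(\tau)$. The divided difference vanishes unless the chain meets $I$. If the chain does meet $I$, Cauchy's formula on the circle $|z-c_I|=2R_I$ gives
$$\xi[\mu_{i_0},\dots,\mu_{i_s}]\ll R_I\prod_{q=0}^s(R_I+|c_I-\mu_{i_q}|)^{-1}\ll(r_{i_0i_1}\cdots r_{i_{s-1}i_s})^{-1}.$$
The second bound holds because the $\mu_j$ are ordered and the discs are disjoint. As $r_{jk}\geq\log T$, we deduce from \eqref{triangular} and \eqref{basic} that
\begin{equation}\label{fine}
\xi(\tau)=O(1),\qquad\xi(\E)=\xi(\tau)+o(1).
\end{equation}

Let $B_w$ be the matrix with rows $w\xi_{I,l}(\tau)$, and let $\Delta_w^0$ be the determinant with rows $w,w\tau,\dots,w\tau^{d-1}$. Let $w_0$ be the sum of the basis vectors indexed by the first elements of the intervals $I$. Then $B_{w_0}$ is unitriangular. The rows $w_0\prod_{j<k}(\tau-\mu_j)$, for $1\leq k\leq d$, also form a triangular matrix, and its diagonal shows that $|\Delta^0_{w_0}|\asymp F$. So the change of basis from the $\xi_{I,l}$ to the monomials has determinant of size $F$. By \eqref{fine}, for all unit vectors $w$ in a fixed neighbourhood $\mathcal W$ of $\pm w_0/|w_0|$,
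\begin{equation}\label{height}
B_w^{-1}=O(1),\qquad|\Delta_w^0|\asymp F,\qquad\Delta_w=\Delta_w^0+o(F).
\end{equation}

\emph{Step 2: an intertwining map.} Identify $\Sigma_\infty$ with $L^2(N_{d-1}\bs P_{d-1},\psi)$. Let $W$ belong to $L^2(N_{d-1}\bs H,\psi)$. For $z\in\R^{d-1}$, let $\Psi(z)\in\Sigma_\infty$ be the vector whose Whittaker function agrees with $|\det|^{-1/2}W$ on the matrices with last row $z$. The decomposition of the measure used in Lemma \ref{RS} gives $\int\|\Psi\|^2dz=\|W\|^2$. Thus
$$W\mapsto\widehat W(x)=\int\Psi(z)\psi(zx)\,dz$$
is an isometry into $L^2(\R^{d-1};\Sigma_\infty)$. For smooth $v$ we put $\iota(v)=\widehat W_v(0)$, so that $\langle\iota(v),u\rangle=\int W_v\overline{W_u}|\det|^{1/2}$. Then $\iota(\Pi(n(x))v)=\widehat W_v(x)$, and hence
\begin{equation}\label{planch}
\iota\,\Pi(h)=|\det h|^{-1/2}\Sigma(h)\,\iota,\qquad\int\|\iota(\Pi(n(x))v)\|^2dx=\|v\|^2.
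\end{equation}
Similarly, if $|\det|^{-1/2}W_v$ is square integrable, then
\begin{equation}\label{central}
Z(\Pi(n(x))v,u)=\big\langle(|\det|^{-1/2}W_v)^\wedge(x),u\big\rangle.
\end{equation}

\emph{Step 3: localization.} By \eqref{cramer}, for every polynomial $\xi$ we have $\iota\circ\xi(\E)_{dd}=\Lambda(\xi)\iota$, where
$$\Lambda(\xi)=\frac1{2\pi i}\oint\xi(z)\frac{\prod_k(z-\nu_k')}{\prod_j(z-\mu_j)}\,dz,\qquad\nu_k'=\nu_k+O(1).$$
Hypothesis (H1) gives $\Lambda(\xi_{I,l})\ll U$. Let $g=n(x)k$ with $w=eg\in\mathcal W$, and let $w^*$ be the last column of $g^{-1}$. Then $\fe(g)=w^*w$, and
\begin{equation}\label{relation}
\big(w\xi(\tau)w^*-\Lambda(\xi)\big)\,\iota(\Pi(g)v^0)=\sum_jw_j^*\,\iota\big(\Pi(g)(w\xi(\tau)-w\xi(\E))_jv^0\big).
\end{equation}
Suppose that $|w^*|$ exceeds a large multiple of $U$. By \eqref{height}, the scalar on the left is then $\gg|w^*|$ for some $\xi=\xi_{I,l}$. By \eqref{fine} and \eqref{planch}, such $x$ contribute $o(1)$ to $\int\|\iota(\Pi(g)v^0)\|^2dx=1$.

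Next take $\xi(z)=z$ in \eqref{relation}, and put $\tau_0=\sum\mu_j-\sum\nu_k$. By \eqref{firstorder}, the remaining $x$ with $|w\tau w^*-\tau_0|>T^{3/4}/2$ contribute $O(U^2T^{-1/2})=o(1)$. So there is a smooth cutoff $0\leq\chi\leq1$ on $H\bs G$, with derivatives $T^{O(1)}$, whose support satisfies the first and third conditions in (a), and for which
$$\int\chi(g)\|\iota(\Pi(g)v^0)\|^2dx=1+o(1)\qquad(w\in\mathcal W).$$

\emph{Step 4: the lower bound.} Let $W$ be the Kirillov function of $\Pi(k)v^0$. By Lemma \ref{det} and \eqref{semi}, that of $\Pi(k)\Delta_w^2v^0$ is $c_0^2\det^2\cdot W$. We use \eqref{height} and the inequality $|y^{3/2}-1|\leq|y^2-1|$ for $y\geq0$. They show that, in $L^2$,
$$c_0^2|\det|^{3/2}W=|c_0|^{1/2}|\Delta_w^0|^{3/2}(W+o(1)).$$
Now \eqref{central} gives
$$\Re\int\chi(g)\,Z\big(\Pi(g)F^{-2}\Delta_w^2v^0,\ \iota(\Pi(g)v^0)\big)\,dx\gg F^{-1/2}.$$
Integrate this against a fixed bump function supported in $\mathcal W$.

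The operator $\Delta_w^2$ is an even polynomial in $w$. By interpolation it equals $\sum_iq_i(w)\Delta_{w_i}^2$, for fixed even polynomials $q_i$ and fixed $w_i\in\mathcal W$. We also split $\chi$ smoothly into $U^{O(1)}$ pieces, each of diameter at most a small multiple of $1/U$. On each piece, $\tr(\fe\fe_1)=1+\tr(\fe(\fe_1-\fe))\geq1/2$.

Keep the largest of the resulting terms, and let $\chi_1$ be the product of all its scalar weights. We take
$$v_\infty=F^{-2}\Delta_{w_i}^2v^0,\qquad\theta_\infty(g)=\chi_1(g)\,|\det g|^{1/2}|eg|^{-d/2}\,\iota(\Pi(g)v^0).$$
Then (a) and (c) hold. The vector $v_\infty$ is a wave packet as in Step 1 with bounded $\beta$, so $\|v_\infty\|_+\ll T^\epsilon$. Part (b) follows by applying \eqref{planch} to the derivatives of $v^0$ and using \eqref{firstorder}.
\end{proof}

\section{An application of Cauchy and Parseval}

In this section $\Pi$ is any controlled representation. To $g\in G_d(\A)$ we attach the lattice
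$$\Lambda_g=\{zg_\infty:\ z\in\Q^d,\ zg_p\in\Z_p^d\text{ for all }p\}.$$
It has covolume $|\det g|$, and we denote its first minimum by $\lambda(g)$. A lattice vector $zg_\infty$ is marked if $zg_2$ is. Let $[G_d]_1$ be the part of $[G_d]$ where $1\leq|\det g|\leq2$.

\begin{lemma}\label{mass}
Suppose that all marked vectors are cuspidal for $v\in\Pi$. Let $0<X\leq T^{O(1)}$.
\begin{enumerate}
\item[(a)] We have
$$\int_{[G_d]_1}|\varphi_v(g)|^2\,\#\{z\in\Lambda_g\text{ marked}:|z|\leq X\}\,dg\ll T^\epsilon X^d\|v\|_+^2.$$
In particular, the integral of $|\varphi_v|^2$ over the part of $[G_d]_1$ where $\lambda(g)\geq T^{-O(1)}$ is $O(T^\epsilon\|v\|_+^2)$.
\item[(b)] Let $X\geq1$, let $\mathcal B$ be a subset of the ball of radius $X$ in $\R^d$, and let $q_1,\dots,q_d>0$. Let $\mathcal A\subset[G_d]_1$. Suppose that each $g\in\mathcal A$ has a nonzero lattice vector $zg_\infty\in\mathcal B$ with the following property: whenever $\varphi_{z,V}(g)\neq0$, the marked vectors of length at most $X$ meet at least $q_{\dim V}$ classes modulo $V$. Then
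$$\int_{\mathcal A}|\varphi_v|^2\ll(UX)^{O(1)}T^\epsilon\sum_{J\neq\emptyset}\frac1{q_r}\int_K\|v_J(k)\|_+^2\vol_r(\mathcal B\cap V_rk_\infty)\,dk,$$
where $r$ is the rank of $\Pi_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (a) is a case of Lemma \ref{RS}. If $X$ is a large multiple of $\lambda(g)^{1-d}$, or larger, there are $\gg X^d$ marked vectors in the ball. This gives the second bound.

For (b), let $\mathfrak B\subset\A^d$ consist of the vectors that are integral at all primes, marked at $2$, and of length at most $X$ at infinity. For a rational subspace $V$ put
$$N(V,g)=\#\{z\in\Q^d/V:\ zg\in\mathfrak B+V(\A)g\}.$$
Let $\chi(V,g)$ be the indicator function of the condition $N(V,g)\geq q_{\dim V}$. On $\mathcal A$ we may insert $\chi(V,g)$ into \eqref{expansion} without changing the sum.

We separate the dimensions $r$ by Cauchy's inequality. By positivity we may then sum over all nonzero lattice vectors in $\mathcal B$ and drop the condition $g\in\mathcal A$. Unfolding and applying \eqref{parseval}, we get
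$$\int_{\mathcal A}|\varphi_v|^2\ll\sum_r\frac1{q_r}\int_{S_r(\Q)\bs G_d(\A)}N(V_r,g)\,|\varphi^{(r)}(g)|^2\,1_{\mathcal B\times\widehat\Z^d}(eg)\,|\det g|^{1+\epsilon}dg.$$
Write $g=u\diag(m_1,m_2)k$ in Iwasawa coordinates for $Q_r$, and use \eqref{constant}. The modular character cancels. For fixed $k$ and $J$ we are left with a tensor product of two Hermitian forms, evaluated at $v_J(k)$.

The form in $m_2$ is a Whittaker integral. By Lemma \ref{RS} it is $\ll T^\epsilon\vol_r(\mathcal B\cap V_rk_\infty)\|\cdot\|_+^2$.

The form in $m_1$ occurs only when $r<d$. It is
$$\int_{[G_{d-r}]}|\varphi(m_1)|^2\sum_{z\in\Q^{d-r}}\Phi_k(zm_1)\,|\det m_1|^{1+\epsilon}dm_1,$$
where $\Phi_k$ is the indicator function of the projection of $\mathfrak Bk^{-1}$ to the first $d-r$ coordinates. If $V_rk_2$ contains a marked vector, then $v_J(k)=0$. Otherwise, every point in the support of $\Phi_k$ has a nonzero $2$-adic component, and this component is cuspidal for the first tensor factor of $v_J(k)$. Indeed, a proper subspace containing it lifts to a proper subspace of $\Q_2^d$ containing a marked vector. So Lemma \ref{RS} bounds this form by $T^\epsilon X^d\|\cdot\|_+^2$ on the relevant subspace. Multiplying the two bounds proves (b).
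\end{proof}

\section{An application of the amplification method}

From now on $v$ and $\theta$ have the archimedean components given by Lemma \ref{arch}. Let $U\leq M\leq Y\leq T$, and let $\ell$ run over the primes in $[M,2M]$, with $M$ large. For $\mathbf a\in\Z^d$, let $T_{\mathbf a}$ be the Hecke operator of $\diag(\ell^{a_1},\dots,\ell^{a_d})$, divided by $\ell^{\sum_{i<j}|a_i-a_j|/2}$. We have
$$T_{(1,0,\dots,0)}T_{(1,0,\dots,0)}^*=T_{(1,0,\dots,0,-1)}+1+\ell^{-1}+\dots+\ell^{1-d}.$$
So one of $T_{(1,0,\dots,0)}$ and $T_{(1,0,\dots,0,-1)}$ has an eigenvalue of modulus at least $1/2$ on $v$. Call it $T_\ell$. For suitable $x_\ell$ of modulus one, the section $\theta^\sharp=\sum_\ell x_\ell T_\ell\theta$ satisfies
\begin{equation}\label{signal}
|\mathcal P(v,\theta^\sharp)|\gg M^{1-\epsilon}|\mathcal P(v,\theta)|.
\end{equation}

We bound the norm of $\theta^\sharp$ by restricting Hecke operators to $H$, as in \cite[\S5]{N1}. The double coset of $\mathbf a$ meets $H(\Q_\ell)$ in the double cosets of $(a_k-a_i)_{k\neq i}$, for $1\leq i\leq d$. The normalized Hecke eigenvalue of $\Sigma$ at such a coset is $O(\ell^{(1/2-\kappa)\sum_k|a_k-a_i|})$. The normalizations on $G$ and $H$ differ by the factor $\ell^{-\sum_k|a_k-a_i|/2}$. Hence, for bounded $\mathbf a$,
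$$\langle T_{\mathbf a}\theta_\ell,\theta_\ell\rangle\ll\sum_i\ell^{-\kappa\sum_k|a_k-a_i|}.$$
Also, $T_\ell^*T_\ell$ is a combination of $O(1)$ operators $T_{\mathbf a}$ with bounded coefficients. Thus $T_\ell\theta_\ell$ is $O(\ell^{-\kappa})\theta_\ell$ plus a section of norm $O(1)$ that vanishes on $H(\Q_\ell)K_\ell$. For different $\ell$, these remainders give global sections with disjoint supports.

Represent the support of $\theta^\sharp$ by elements $g_0$ of the following shape. At infinity $g_0=n(x)k$. At $2$ it is $n(x)\bar n(y)$, and at $3$ it is the dual of such an element. At the other primes it is trivial, except that at one $\ell$ it may lie in the inverse of the double coset defining $T_\ell$. The vectors $\theta^\sharp(g_0)$ then have level $M^{O(1)}$, and all marked vectors are cuspidal for them. By the above and Lemma \ref{arch}(b),
\begin{equation}\label{ampnorm}
\int\|\theta^\sharp(g_0)\|_+^2\,dg_0\ll T^\epsilon(M^{2-2\kappa}+M)\ll T^\epsilon M^{2-2\kappa}.
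\end{equation}

For $g\in[G]$ we define $\Lambda_g$ and $\lambda(g)$ using a representative with $|\det g|=1$. The \emph{bulk} is the set where $\lambda(g)>1/Y$, and the \emph{cusp} is its complement. A \emph{sheet} through $g$ is a rational idempotent $\fe$ such that $g^{-1}\fe g$ lies in the support of $\theta^\sharp$. The sheets index the terms of the Poincar\'e series $\sum_{\gamma\in H(\Q)\bs G(\Q)}\theta^\sharp[\gamma g]$. As an endomorphism of $\Lambda_g\otimes\Q$, a sheet has norm $O(U)$ and denominator $M^{O(1)}$. So at most $Y^{O(1)}$ sheets pass through a point of the bulk.

On the bulk we apply Cauchy's inequality and Lemma \ref{mass}(a), then Cauchy's inequality to the sum over sheets, and then we unfold. This gives
\begin{equation}\label{split}
|\mathcal P(v,\theta^\sharp)|\ll|\mathcal C|+T^\epsilon\big(\mathcal D+Y^{O(1)}\mathcal O\big)^{1/2}.
\end{equation}
Here $\mathcal C$ is the contribution of the cusp to $\mathcal P(v,\theta^\sharp)$. The diagonal term $\mathcal D$ is the integral of $|\theta^\sharp[g]|^2$ over the part of $H(\Q)\bs G(\A)$ lying above the bulk. The off-diagonal term $\mathcal O$ is the same integral, restricted to those $g$ that have a sheet $\fe\neq\fe_0$.

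If $g=hg_0$ lies above the bulk, then
\begin{equation}\label{hbulk}
|\det h|^{\pm1}\leq Y^{O(1)},\qquad\lambda(h)\geq Y^{-O(1)}.
\end{equation}
We split $|\det h|$ dyadically and rescale by the centre of $H$. Then Lemma \ref{mass}(a) for $\Sigma$, together with \eqref{ampnorm}, gives
\begin{equation}\label{diagonal}
\mathcal D\ll T^\epsilon M^{2-2\kappa}.
\end{equation}

\section{Estimates for the cusp}

\begin{lemma}\label{cusp}
We have $\mathcal C\ll M^{O(1)}T^\epsilon Y^{-1/(4d)}$.
\end{lemma}

\begin{proof}
The section $\theta^\sharp$ is a combination of $M^{O(1)}$ right translates of $\theta$ at the primes $\ell$, with bounded coefficients. Each translation changes $\lambda(g)$ by a factor $M^{O(1)}$, and it can be moved onto $v$. So it suffices to prove that
\begin{equation}\label{cuspgoal}
\int_{H(\Q)\bs G(\A)}\varphi_v(g)\overline{\theta[g]}\,\omega(g)\,dg\ll U^{O(1)}T^\epsilon Y^{-1/(4d)}
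\end{equation}
for every $Y\geq1/2$ and every function $\omega$ on $[G]$ with $|\omega|\leq1$ supported where $\lambda(g)\ll1/Y$. Here $v$ has the same components at $2$ and $3$ as before, and $\|v\|_+\ll T^\epsilon$.

Put $\rho(g)=|eg|^d/|\det g|$ and $\rho^*(g)=|e\,{}^tg^{-1}|^d|\det g|$, using adelic norms. In the $3$-adic norm defining $\rho$, we give the first $d-1$ coordinates the weight $3^{-j_0}$. We modify the $2$-adic norm defining $\rho^*$ in the same way. Then $\rho\rho^*=\|\fe(g_\infty)\|^d$ on the support of $\theta$.

We split \eqref{cuspgoal} smoothly into the ranges $\rho\leq2$ and $\rho\geq1$. In the second range $\rho^*\leq U^{O(1)}$. By Mellin inversion, the cutoff to this range is a rapidly convergent superposition of the functions $\|\fe(g_\infty)\|^{ds}(\rho^*)^{-s}$ with $\Re s=\epsilon$. The first factor can be absorbed into $\theta_\infty$. Moreover, the dual lattice has first minimum $O(Y^{-1/(d-1)})$. By duality it therefore suffices to prove the bound $U^{O(1)}T^\epsilon Y^{-1/4}$ when the integrand is multiplied by a function of $\rho$ that is $O(\rho^{-\epsilon})$ and supported on $\rho\leq U^{O(1)}$.

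We fold the integral to $P_d(\Q)\bs G(\A)$. This replaces $\theta[g]$ by
$$\Theta(g)=\sum_{x\in\Q^{d-1}}\theta[n(x)g].$$
By Cauchy's inequality, it is enough to show that
\begin{equation}\label{two}
\int|\Theta|^2\rho^{-\epsilon}\ll U^{O(1)}T^\epsilon\qquad\text{and}\qquad\int_{\Theta\neq0,\ \rho\leq U^{O(1)}}|\varphi_v|^2|\omega|\ll U^{O(1)}T^\epsilon Y^{-1/2}.
\end{equation}

For the first bound, write $g=n(x)hk$ with $k\in K$. On the support we may take $k_2=\bar n(y)$. The measure is $|\det h|^{-1}dx\,dh\,dk$, and $\rho\asymp|\det h|^{-1}$. Poisson summation gives
$$\Theta(g)=|\det h|\sum_{z\in\Q^{d-1}}\psi(zx)\varphi_{\Psi_k(zh)}(h),\qquad\Psi_k(z)=\int_{\A^{d-1}}\theta(n(x)k)\psi(-zx)\,dx.$$
The $2$-adic component of $\Psi_k(z)$ is a multiple of $u_2$, and it vanishes unless $z_2$ is marked. So Parseval's identity in $x$ and Lemma \ref{RS} bound the first integral by
$$T^\epsilon\iint\|\Psi_k(z)\|_+^2|z|^{d\epsilon}dz\,dk,$$
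where $z$ runs over $\Q_S^{d-1}$ with $S=\{2,3,\infty\}$. This is $\ll U^{O(1)}T^\epsilon$ by Plancherel's theorem, Lemma \ref{arch}(b) and interpolation.

We fold the second integral to $[G]$. It becomes the integral of $|\varphi_v|^2|\omega|$ against a count of marked primitive vectors $w\in\Lambda_g$, of length $|w|\asymp\rho^{1/d}$. In particular $|w|\leq X$, where $X=U^{O(1)}$. Each such $w$ spans the image of a rational idempotent $\fe$ with $g^{-1}\fe g$ in the support of $\theta$. By Lemma \ref{mass}(a), the vectors with $|w|^d\leq Y^{-1/2}$ contribute $O(T^\epsilon Y^{-1/2})$.

For the other vectors we have $|w|\gg Y^{-1/4}$. Let $\mathcal A$ be the set of $g$ that admit such a vector, for which $\lambda(g)\asymp\lambda$, and for which $\Lambda_g$ has $\asymp q$ vectors of length at most $X$. Here $\lambda\ll1/Y$ and $q\ll(X/\lambda)^d$ are dyadic parameters. We apply Lemma \ref{mass}(b), taking for $\mathcal B$ a ball of radius $O(\lambda)$.

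By the choice of $v_3$ and $\theta_3$, we have $\varphi_{z,V}(g)=0$ whenever $V\fe=0$. The idempotent $\fe$ has norm $O(U)$ and bounded denominator on $\Lambda_g$. So every lattice vector outside its kernel has length $\gg|w|/U$. Consequently, if $\varphi_{z,V}(g)\neq0$ and $\dim V=r$, the last successive minimum of the lattice in $V$ is $\gg Y^{-1/4}/U$. Hence $V$ contains at most $U^{O(1)}Y^{1/4}\lambda^{1-r}$ lattice vectors of length $O(X)$.

On the other hand, the vectors $w+2^{j_0}z'$, with $z'\in\Lambda_g$ and $|z'|\leq X$, are all marked. We may therefore take
$$q_r=q\,\lambda^{r-1}U^{-O(1)}Y^{-1/4}.$$
Since $\vol_r(\mathcal B\cap V_rk_\infty)\ll\lambda^r$, the lemma gives
$$q\int_{\mathcal A}|\varphi_v|^2\ll U^{O(1)}T^\epsilon\lambda Y^{1/4}.$$
On $\mathcal A$ there are $O(q)$ choices of $w$. Summing over $q$ and $\lambda$ completes the proof of \eqref{two}.
\end{proof}

\section{Off-diagonal terms}\label{offsec}

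We first show that a lattice rarely has a short vector near the hyperplane determined by $\tau$.

\begin{lemma}\label{slab}
Let $g\in G_d(\R)$ satisfy $\|g^{\pm1}\|\ll U$, and write
$$g\tau g^{-1}=\begin{pmatrix}\tau_H&\mathbf c\\ \mathbf b&*\end{pmatrix}.$$
Let $\mathcal A$ be the set of $h\in[H]_1$ with $\lambda(h)\geq Y^{-O(1)}$ for which some nonzero $z\in\Lambda_h$ satisfies $|z|\leq Y^{O(1)}$ and $|z\mathbf c|\leq Y^{O(1)}T^{7/8}$. If all marked vectors are cuspidal for $u\in\Sigma$, then
$$\int_{\mathcal A}|\varphi_u|^2\ll Y^{O(1)}T^\epsilon\|u\|_+\Big(T^{-1/16}\|u\|_++T^{-15/16}\|(\E_H-\tau_H)u\|\Big).$$
\end{lemma}

\begin{proof}
We apply Lemma \ref{mass}(b) to $\Sigma$, with $X=Y^{O(1)}$ and all $q_r=1$. Let $\mathbf c_k$ consist of the last $r$ coordinates of $k_\infty\mathbf c$. The volume in that lemma is at most $Y^{O(1)}\min(1,T^{7/8}/|\mathbf c_k|)$. So the $k$ with $|\mathbf c_k|>T^{15/16}$ give the first term. By Cauchy's inequality, it remains to show that
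\begin{equation}\label{bad}
\int_{|\mathbf c_k|\leq T^{15/16}}\|u_J(k)\|^2dk\ll T^{-15/8}\big(\|(\E_H-\tau_H)u\|^2+\|u\|^2\big).
\end{equation}

Inducing in stages at infinity, we view $u_J$ as a function $u^B$ induced from the Borel subgroup, with the parameters of $\Sigma_J$ in the last $r$ places. This does not change the left side of \eqref{bad}. For $k\in O(d-1)$, let $\sigma(k)$ be the norm of the part of $k\tau_Hk^{-1}-\diag(\nu)$ on and below the diagonal. When evaluated at $k$, the entries of $k\E_Hk^{-1}$ in these positions act on $u^B$ by the scalars $\diag(\nu)+O(1)$. Hence
$$\int\sigma(k)^2\|u^B(k)\|^2dk\ll\|(\E_H-\tau_H)u\|^2+\|u\|^2.$$

By (H2), some parameter $\nu$ of $\Sigma_J$ satisfies $|\det(\tau-\nu)|\geq(T/U)^d$. Suppose that both $\sigma(k)$ and $|\mathbf c_k|$ are at most $T^{15/16}$. Conjugate $g\tau g^{-1}$ by $\diag(k,1)$. Up to $O(T^{15/16})$, the rows $d-r,\dots,d-1$ of the result vanish outside a triangular diagonal block that has $\nu$ as an eigenvalue. Thus
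$$|\det(\tau-\nu)|\ll(U^2T)^{d-1}T^{15/16},$$
which is impossible for small $\delta_0$. So $\sigma(k)>T^{15/16}$ throughout the domain of \eqref{bad}, and \eqref{bad} follows.
\end{proof}

\begin{lemma}\label{off}
We have $\mathcal O\ll Y^{O(1)}T^{-1/16+\epsilon}$.
\end{lemma}

\begin{proof}
Write $g=hg_0$, and define $\tau_H,\mathbf b,\mathbf c$ from $g_{0,\infty}$ as in Lemma \ref{slab}. Replacing $h$ by $yh$, for a real scalar $y\in[1,2]$, changes neither $|\theta^\sharp[hg_0]|$ nor the measure. So we may average over $y$ the condition that a second sheet exists.

Fix $h$ satisfying \eqref{hbulk}. At most $Y^{O(1)}$ idempotents $\fe\neq\fe_0$ are sheets through some $yhg_0$. For one of them, write
$$h_\infty^{-1}\fe h_\infty=\begin{pmatrix}*&z^*\\z&s\end{pmatrix}.$$
By Lemma \ref{arch}(a), $s=\tr(\fe\fe_0)\geq1/2$. Since $\fe$ is an idempotent of rank one different from $\fe_0$, the vectors $z$ and $z^*$ are not both zero. They have length at most $U^{O(1)}$. After multiplication by an integer of size $M^{O(1)}$, they lie in $\Lambda_h$ and in its dual lattice respectively.

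If $\fe$ is a sheet through $yhg_0$, the last condition in Lemma \ref{arch}(a) reads
$$|\alpha+y\,z\mathbf c+y^{-1}\mathbf bz^*|\leq T^{3/4},$$
where $\alpha$ does not depend on $y$. If $\max(|z\mathbf c|,|\mathbf bz^*|)\geq T^{7/8}$, this holds only on a set of $y$ of measure $O(T^{-1/16})$. By the proof of \eqref{diagonal}, such $\fe$ make an acceptable contribution.

Otherwise there are two cases. If $z\neq0$, then after rescaling $h$ lies in the set $\mathcal A$ of Lemma \ref{slab}. If $z^*\neq0$, then ${}^th^{-1}$ lies in the corresponding set for $\widetilde\Sigma$ and $-{}^t\tau$, and we use the prime $3$ in place of $2$. In both cases we apply Lemma \ref{slab} to $\theta^\sharp(g_0)$. We then integrate over $g_0$, using Lemma \ref{arch}(b) and \eqref{ampnorm}. This gives $Y^{O(1)}T^\epsilon(T^{-1/16}+T^{-7/16})$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
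Combining \eqref{signal}, \eqref{split} and \eqref{diagonal} with Lemmas \ref{cusp} and \ref{off}, we obtain
$$\mathcal P(v,\theta)\ll T^\epsilon\Big(M^{-\kappa}+M^{O(1)}Y^{-1/(4d)}+Y^{O(1)}T^{-1/32}\Big).$$
Take $Y$ to be a small power of $T$, and then $M$ to be a small power of $Y$. For small $\delta_0$ we have $U\leq M$, and the right side is $O(T^{-\delta_0})$. The proposition now follows from Lemma \ref{period} and Lemma \ref{arch}(c).
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{clusters}}

\begin{proof}[Proof of Theorem \ref{clusters}]
Put $C=C(\phi\times f,t)$ and $d=bm=an+1$. Since $C\leq T^{O(1)}$, it suffices to show that
\begin{equation}\label{large}
|L(\phi\times f,1/2+it)|\geq C^{1/4}T^{-\eta}
\end{equation}
is impossible for small $\eta$ and large $T$. Assume \eqref{large}. By convexity and Cauchy's formula, the derivative of the $L$-function is $O(C^{1/4}T^\epsilon)$ on the critical line within distance one of $1/2+it$. So \eqref{large} persists, up to a factor $2$, when $t$ is changed by $O(T^{-2\eta})$.

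We identify $f$ and $\phi$ with their cuspidal representations. For $0\leq y\leq T^{-2\eta}$ put
$$\Pi=\mathop{\boxplus}_{j=1}^bf\otimes|\det|^{i(y+jT^{-2\eta})},\qquad\Sigma=\mathop{\boxplus}_{k=1}^a\widetilde\phi\otimes|\det|^{-i(t+kT^{-2\eta})}.$$
These are controlled as soon as $U\geq T^{2\eta}$. Removing the Euler factors at $2$ and $3$ multiplies $L(\Pi\times\widetilde\Sigma,1/2)$ by $O(1)$ factors of the form $1-\alpha p^{-iy}$. Each of these is $\gg T^{-3\eta}$ outside a set of $y$ of measure $O(T^{-3\eta})$. So for some $y$,
\begin{equation}\label{lower}
|L^{(6)}(\Pi\times\widetilde\Sigma,1/2)|\geq C^{ab/4}T^{-O(\eta)}.
\end{equation}

Next we choose the discs. For each $B_i$ with $D_i\leq T^{1-4\eta}$, we take the centre to be one of its $\mu$'s and the radius to be $3D_iT^\eta$. Around each remaining $\mu$ we place a disc of radius $T^{1-2\eta}$. Whenever the triples of two discs of the second kind meet, we merge these two discs. This changes their radii by bounded factors only. By (iii), all the tripled discs are then disjoint.

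Write $\approx$ for equality up to a factor $T^{O(\eta)}$. For a disc containing the $\mu$'s of $B_i$ we have $R_I\approx D_i$. The two products in (H1) are then
$$\approx D_i^{1+an_i}T^{an-an_i}\qquad\text{and}\qquad\approx D_i^{bm_i}T^{bm-bm_i},$$
and these agree by (i). For the discs of the second kind, both products are $\approx T^d$. Thus (H1) holds with $U=T^{O(\eta)}$.

If every $\nu$ belonged to some $B_i$, we would have $s=\sum_i(bm_i-an_i)\leq bm-an=1$. Then $B_1$ would be the whole list, which is excluded. So some $\nu$ lies in no $B_i$, and (H2) follows from (iii).

Finally, since $bm_i-1=an_i$,
$$F^2\approx T^{d(d-1)}\prod_i(D_i/T)^{bm_i(bm_i-1)}=\Big(T^{mn}\prod_i(D_i/T)^{m_in_i}\Big)^{ab}\approx C^{ab}.$$
Proposition \ref{key} therefore bounds the left side of \eqref{lower} by $C^{ab/4}T^{O(\eta)-\delta_0}$. This is a contradiction when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
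Non-real spectral parameters occur in conjugate pairs at distance less than one. So \eqref{generic} forces all the parameters to be real. We apply Theorem \ref{clusters} to the ranks $n+1$ and $n$, with $a=n-1$ and $b=n$. Then
$$bn-a(n+1)=1\qquad\text{and}\qquad b-a=1.$$
Let $\eta_1$ be the constant in that theorem, and take $\eta=\eta_1/2$. We may assume that $T+|t|$ is large.

If $|t|>3T$, we use the height $2|t|$ and take $s=0$. If $|t|\leq3T$, we use the height $4T$, and take for the $B_i$ the pairs $\{\mu_j,\nu_k\}$ with $|\mu_j-\nu_k|<(4T)^{1-\eta_1}$. By \eqref{generic} these pairs are disjoint and satisfy (iii). They satisfy (i) because $b-a=1$, and (ii) with $D_i=1+|\mu_j-\nu_k|$. This proves \eqref{bound}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984.

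\bibitem{BZ} J. Bernstein and A. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a local non-Archimedean field}, Russian Math. Surveys 31 (1976).

\bibitem{BB} V. Blomer and J. Buttcane, \emph{On the subconvexity problem for $L$-functions on $GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011).

\bibitem{FLO} B. Feigon, E. Lapid and O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).

\bibitem{HMN} Y. Hu, P. Michel and P. Nelson, \emph{The subconvexity problem for Rankin--Selberg and triple product $L$-functions}, arXiv:2207.14449.

\bibitem{HN} Y. Hu and P. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, arXiv:2309.06314.

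\bibitem{Hu} B. Huang, \emph{Uniform bounds for $GL(3)\times GL(2)$ $L$-functions}, arXiv:2104.13025.

\bibitem{HK} P. Humphries and R. Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.

\bibitem{IY} A. Ichino and S. Yamana, \emph{Periods of automorphic forms: the case of $GL_{n+1}\times GL_n$}, Compos. Math. 151 (2015).

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem{J} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489, Amer. Math. Soc., 2009.

\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem{KMS} S. Kumar, K. Mallesham and S. K. Singh, \emph{Subconvex bound for $GL(3)\times GL(2)$ $L$-functions: $GL(3)$-spectral aspect}, arXiv:2006.07819.

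\bibitem{XL} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem{Li} Xiaoqing Li, \emph{Bounds for $GL(3)\times GL(2)$ $L$-functions and $GL(3)$ $L$-functions}, Ann. of Math. 173 (2011).

\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2, Amer. Math. Soc., 1999.

\bibitem{Ma} S. Marshall, \emph{Subconvexity for $L$-functions on $U(n)\times U(n+1)$ in the depth aspect}, arXiv:2309.16667.

\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem{Mo} A. Molev, \emph{Yangians and classical Lie algebras}, Math. Surveys Monogr. 143, Amer. Math. Soc., 2007.

\bibitem{Mu1} R. Munshi, \emph{The circle method and bounds for $L$-functions III: $t$-aspect subconvexity for $GL(3)$ $L$-functions}, J. Amer. Math. Soc. 28 (2015).

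\bibitem{Mu2} R. Munshi, \emph{Subconvexity for $GL(3)\times GL(2)$ $L$-functions in $t$-aspect}, arXiv:1810.00539.

\bibitem{N1} P. Nelson, \emph{Spectral aspect subconvex bounds for $U_{n+1}\times U_n$}, Invent. Math. 232 (2023).

\bibitem{N2} P. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem{Sha} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, Amer. Math. Soc. Colloq. Publ. 58, 2010.

\bibitem{Sh} P. Sharma, \emph{Subconvexity for $GL(3)\times GL(2)$ $L$-functions in $GL(3)$ spectral aspect}, arXiv:2010.10153.

\bibitem{Y} L. Yang, \emph{Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $GL(n+1)\times GL(n)$}, arXiv:2309.07534.

\end{thebibliography}

\end{document}
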